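\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\CC{\mathbb C}
\newcommand\Ss{\mathcal S}
\newcommand\Ee{\mathcal E}
\newcommand\Ff{\mathcal F}
\newcommand\Bb{\mathcal B}
\newcommand\Kk{\mathcal K}
\newcommand\Ww{\mathcal W}
\newcommand\Xx{\mathcal X}
\newcommand\Yy{\mathcal Y}
\newcommand\Nn{\mathcal N}
\newcommand\Dd{\mathcal D}
\newcommand\Ll{\mathcal L}
\newcommand\ee{\mathbf e}
\newcommand\dbar{\bar\partial}
\newcommand\tr{\operatorname{tr}}
\newcommand\Op{\operatorname{Op}}
\newcommand\ad{\operatorname{ad}}
\renewcommand\tilde\widetilde
\newcommand\sect[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newcommand\pp[1]{\par\medskip\noindent #1\ }
\newcommand\pf{\par\smallskip\noindent\underline{Proof}: }
\newcommand\fin{\hfill Q.E.D.\par}

\begin{document}

\title{UNITARY STAR-PRODUCTS FOR SYMPLECTIC REFLECTION ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}

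\begin{abstract}
The Moyal product is short and has a positive supertrace. For every finite subgroup $G$ of $Sp(V)$, we find all the parameters $c$ for which the Symplectic Reflection Algebra $H_c$ is given by a star-product with these two properties. They form an explicit convex polyhedron, and they are the real $c$ such that $H_{\tau c}$ is simple for $0\le\tau\le1$. We also construct unitary short star-products, of the kind predicted by Beem, Peelaers and Rastelli, for the quantizations of every quotient singularity $V/G$, from $c=0$ up to the first walls. Both results come from a Hermitian--Einstein equation on the Fock space, which we solve.
\end{abstract}

\maketitle

\sect{INTRODUCTION}

Let $W$ be the Weyl Algebra of a complex symplectic space $V$, and $G$ a finite subgroup of $Sp(V)$. By the work of J. Alev, M.A. Farinati, T. Lambre and A.L. Solotar [1] and of P. Etingof and V. Ginzburg [6], the deformations of $G*W$ are the Symplectic Reflection Algebras $H_c$, with relations
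\[
[x,y]=\kappa(x,y):=\omega(x,y)+\sum_{s\in\Ss}c_s\,\omega_s(x,y)\,s,\qquad x,y\in V,
\]
where $\Ss$ is the set of symplectic reflections of $G$. G. Pinczon [18] obtained these algebras as star-products on $\Lambda=S(V)\rtimes G$. He used the symmetrization map and a recursive formula of Berezin, and suggested that the structure of $H_c$ could be studied from there.

The Moyal product has two properties which symmetrization is not designed to preserve. It is \emph{short}: a product of elements of degrees $k$ and $l$ has no term of degree less than $|k-l|$. It is \emph{unitary}: evaluation at $0$ is a supertrace [19], and this supertrace defines a positive Hermitian form. C. Beem, W. Peelaers and L. Rastelli [2] predicted from superconformal field theory that hyperk\"ahler cones carry such star-products. P. Etingof and D. Stryker [8] reduced shortness to the nondegeneracy of a twisted trace. Nondegeneracy passes from one parameter to very general ones. Positivity is an infinite system of inequalities, and it is not even clear that it survives for small $c$. It was studied in full for Kleinian singularities of type $A$ in [7], and there are integral formulas for the trace when the algebra is a quantized Higgs or Coulomb branch [5], [14]. A general $H_c$ has no known model of that kind, and no Dunkl operators.

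In this paper we treat all groups $G$ by a single method. Fix a $G$-invariant quaternionic structure $j$ on $V$. Say that $c$ is \emph{real} if $c_{s^{-1}}=\overline{c_s}$. Let $\Ee$ be the finite set of subspaces spanned by planes $V_s=(1-s)V$, $s\in\Ss$. For $E\in\Ee$, let $G_E$ be the group generated by the $s$ with $V_s\subset E$, let $H_c(E)$ be the Symplectic Reflection Algebra of $(E,G_E)$, and put
\[
\zeta_E(c)=\dim E+2\sum_{V_s\subset E}c_s\,s\ \in Z(\CC G_E).
\]

\pp{THEOREM 1}\par
{\it The following conditions are equivalent.

(1) $H_c$ is given by a unitary short star-product.

(2) $\kappa(x,jx)$ is a positive definite element of $\CC G$ for every $x\neq0$.

(3) $c$ is real, and $\zeta_E(c)$ is positive definite for every nonzero $E\in\Ee$.

(4) $c$ is real, and $H_{\tau c}$ is simple for every $\tau\in[0,1]$.}

\medskip
Condition (3) is a finite list of linear inequalities, read from character tables. Theorem 1 rests on a realization of $H_c$ by creation and annihilation operators. Let $U$ be a finite-dimensional unitary $G$-module. We call a real $c$ \emph{$U$-stable} if $\tr(\zeta_E(c),Q)>0$ for every nonzero $E\in\Ee$ and every nonzero finite-dimensional graded quotient $Q$ of the $S(E)\rtimes G_E$-module $S(E)\otimes U$. Write $a(x)$ for multiplication by $x$.

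\pp{THEOREM 2}\par
{\it For real $c$, the following conditions are equivalent.

(1) $c$ is $U$-stable.

(2) For every nonzero $E\in\Ee$, the space $S(E)\otimes U$ has a graded $G_E$-invariant inner product, with adjunction $\ddagger$, such that the operators
\[
\rho(x)=a(x)+a(jx)^{\ddagger}
\]
and the action of $G_E$ define a representation of $H_c(E)$.

(3) For $\tau\in[0,1]$ and nonzero $E\in\Ee$, no finite-dimensional $H_{\tau c}(E)$-module has a $G_E$-constituent in common with $U$.

When they hold, the conclusion of (2) also holds for $V$, $G$ and $H_c$.}

\medskip
So, with a suitable ordering, the series of Berezin is replaced by a single term of degree $-1$.

\pp{THEOREM 3}\par
{\it Let $\ee$ be a nonzero central idempotent of $\CC G$. If $c$ is $\CC G\ee$-stable, then $\ee H_c\ee$ is given by a unitary short star-product on $\ee\Lambda\ee$. In particular, let $c$ be real, and suppose that the spherical subalgebras of the $H_{\tau c}(E)$, $0\le\tau\le1$, $E\ne0$, have no nonzero finite-dimensional module. Then the spherical subalgebra of $H_c$ is given by a unitary short star-product on $S(V)^G$.}

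\medskip
For spherical subalgebras we prove sufficiency only. We do not decide whether the parameter $c\equiv1$ of the canonical quantization satisfies the hypothesis for every $G$. It does for symmetric groups, see (5.4).

The paper is arranged as follows.

(1) In section 1 we give the definitions and prove that (2) of Theorem 1 is necessary. Contracting the SRA-relations with $\omega$ gives one equation for the inner product, which we call the trace equation.

(2) In section 2 we introduce spaces of operators which decay away from the reflection subspaces.

(3) In section 3 we solve the trace equation, by induction on $E$.

$\bullet$ First step: the solutions on smaller subspaces are added by inclusion and exclusion.

$\bullet$ Second step: the linearized equation is Fredholm, and this gives an exact solution in large degrees.

$\bullet$ Third step: the remaining degrees are treated by a variational argument. Only here is stability used.

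(4) In section 4 we show that the solution satisfies all the SRA-relations and defines a supertrace. Both facts are checked on the Taylor series at $c=0$, and then continued analytically.

(5) In section 5 we deduce the three Theorems.

Several ideas are borrowed. The formula for $\rho(x)$ is the quaternionic rotation of S. Griffeth [10], [11], who proved a non-abelian Hodge theorem for finite-dimensional modules. That is the work closest to Theorem 2. His passage from the trace equation to the full relations takes a trace over the module, which diverges here. The trace equation is the equation of A. King [13], in the infinite-dimensional form proposed by N. Nekrasov [17], [4]. The induction on $E$ imitates the quasi-ALE metrics of D. Joyce [12]. Cluster decompositions and limits of translates come from the $N$-body problem [9]. The calculus of (2.1) and (2.3) is that of R. Werner [21], and the argument of (3.7) is modelled on K. Uhlenbeck and S.T. Yau [20].

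\sect{(1) UNITARY STAR-PRODUCTS AND THE TRACE EQUATION}

\pp{(1.1)} Since $G$ lies in a maximal compact subgroup of $Sp(V)$, there are a $G$-invariant Hermitian product, antilinear in the first variable, and an antiunitary map $j$ commuting with $G$, such that $j^2=-1$ and $\omega(x,y)=\langle jx,y\rangle$. Let $\pi_E$ denote the orthogonal projection on a subspace $E$. For $s\in\Ss$ the plane $V_s$ is $j$-stable. We put $\pi_s=\pi_{V_s}$ and $\omega_s(x,y)=\omega(\pi_sx,\pi_sy)$.

The parameter $c$ is a conjugation-invariant function on $\Ss$, and $H_c$ is the quotient of $T(V)\rtimes G$ by the relations $[x,y]=\kappa(x,y)$. It is filtered and $\mathbb Z/2$-graded, with $V$ in degree $1$, and $\operatorname{gr}H_c=\Lambda$ [6].

For $E\in\Ee$, let $\Ss_E=\{s\in\Ss: V_s\subset E\}$. This is the set of symplectic reflections of $G_E$, a group which acts trivially on $E^\perp$. We write $\zeta_E=\dim E+\gamma_E$. If $(x_i)$ is an orthonormal basis of $E$, then $\zeta_E=\sum_i[x_i,jx_i]$ in $H_c(E)$.

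\pp{(1.2)} Let $b\mapsto b^\circ$ be the antilinear anti-automorphism of $\Lambda$ with $x^\circ=-jx$ and $g^\circ=g^{-1}$. Let $\ee$ be a central idempotent of $\CC G$. A \emph{star-product} giving $\ee H_c\ee$ is a product $b*b'=q^{-1}(q(b)q(b'))$, where $q:\ee\Lambda\ee\to\ee H_c\ee$ is linear, preserves filtration and parity, and satisfies $\operatorname{gr}q=Id$.

It is \emph{short} if $b*b'$ has no component of degree less than $|\deg b-\deg b'|$ (see [8], and [15] for noncommutative graded algebras). It is \emph{unitary} if $\ee H_c\ee$ has an even supertrace $T$ such that
\[
(b,b')=T\big(q(b^\circ)\,q(b')\big)
\]
is a positive definite Hermitian form for which different degrees are orthogonal.

\pp{(1.3) LEMMA}\par
{\it In Theorem 1, (1) implies (2), and (2) implies (3).}

\pf In degree $0$, the form of (1.2) is a $G$-invariant inner product on $\CC G$. For $\xi\in\CC G$,
\[
(x\xi,x\xi)+\big((jx)\xi,(jx)\xi\big)=T\big(\xi^\circ[x,jx]\xi\big)=\big(\xi,\kappa(x,jx)\xi\big).
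\]
This gives (2). Now $\kappa(x,jx)=|x|^2+\sum c_s|\pi_sx|^2s$ is self-adjoint for all $x$ only if $c$ is real. Sum over an orthonormal basis of $E$, and keep the terms which lie in $\CC G_E$. Both operations preserve positive definiteness, and the result is $\zeta_E$. \fin

\pp{(1.4)} From now on $c$ is real and $U$ is fixed. Let $\Ff_E$ be the completion of $S(E)\otimes U$ for the Fock inner product, so that $[a(x)^*,a(y)]=\langle x,y\rangle$. The group $G_E$ acts diagonally. Let $N$ be the degree operator, and $\Pi_k$ the projection on degrees $\le k$. An operator is \emph{finite} if $A=\Pi_kA\Pi_k$ for some $k$, and \emph{invariant} if it commutes with $N$ and $G_E$. If $F\subset E$, an operator $A$ on $\Ff_F$ is identified with $A\otimes1$ on $\Ff_E$.

A \emph{metric} is a bounded, positive, invertible and invariant operator $h$. It defines the inner product $\langle\,\cdot\,,h\,\cdot\,\rangle$, with adjunction $A^\dagger=h^{-1}A^*h$. With $a_i=a(x_i)$, put $\mu(h)=\sum_i[a_i^\dagger,a_i]$, so that
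\begin{equation*}
h\,\mu(h)=\sum_i a_i^*ha_i-\sum_i h\,a_ih^{-1}a_i^*\,h. \tag{1.4.1}
\end{equation*}
Let $\ddagger$ be the adjunction for $(\,\cdot\,,\cdot\,)=\langle\,\cdot\,,2^{-N}h\,\cdot\,\rangle$. Then $\rho(x)=a(x)+\frac12a(jx)^\dagger$, and $\sum_i[\rho(x_i),\rho(jx_i)]=\mu(h)$. So the relations of $H_c(E)$ imply the \emph{trace equation}
\begin{equation*}
\mu(h)=\zeta_E. \tag{1.4.2}
\end{equation*}
Let $Q$ be a nonzero finite-dimensional graded quotient of $S(E)\otimes U$, and $P$ the $h$-orthogonal projection with the same kernel. Since $Pa_i(1-P)=0$,
\begin{equation*}
\tr\big(P\mu(h)\big)=\sum_i\|(1-P)a_iP\|_{HS}^2>0, \tag{1.4.3}
\end{equation*}
the Hilbert--Schmidt norms being those of $h$. Thus stability is necessary for (1.4.2) to be solvable for all $E$. This argument does not use that $h$ is bounded.

\pp{(1.5) LEMMA (maximum principle)}\par
{\it Let $h,h'$ be metrics, and $\lambda_k$ the largest eigenvalue of $h'^{-1}h$ in degree $k$. Assume that $\mu(h)\ge\zeta_E\ge\mu(h')$ in degree $k$, each inequality being taken for its own inner product. If $\lambda_k\ge\lambda_{k+1}$ and, when $k>0$, $\lambda_k\ge\lambda_{k-1}$, then $\lambda_{k+1}=\lambda_k$.}

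\pf Put $\lambda=\lambda_k$, and take $\xi\ne0$ of degree $k$ with $h\xi=\lambda h'\xi$. The assumption gives $\langle\xi,h\mu(h)\xi\rangle\ge\lambda\langle\xi,h'\mu(h')\xi\rangle$. In degree $k-1$ we have $h^{-1}\ge\lambda^{-1}h'^{-1}$. By (1.4.1), $\sum_i\langle a_i\xi,(h-\lambda h')a_i\xi\rangle\ge0$. So $\lambda_{k+1}\ge\lambda$. \fin

\smallskip
In particular, if the two inequalities hold inside an interval of degrees, the maximum of $\lambda_k$ on this interval is reached at one of its ends. Also, two solutions of (1.4.2) with compact difference are equal, since $\lambda_k\to1$.

\sect{(2) WEIGHTED SPACES OF OPERATORS}

In this section $E\in\Ee$ is nonzero and $d=\dim E$. We omit the index $E$ when possible.

\pp{(2.1)} Define commuting derivations, and a Laplacian, by
\[
\partial_iA=[a_i^*,A],\qquad \dbar_iA=[A,a_i],\qquad \Delta=\sum_i\dbar_i\partial_i .
\]
Commutators are taken as forms on $S(E)\otimes U$, and $\nabla A$ stands for any of the $\partial_iA$, $\dbar_iA$. If $A$ and $\nabla A$ are bounded, then $A$ preserves the domain of $N^{1/2}$, which justifies our uses of the Leibniz rule.

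For $z\in E$, let $W_z=\exp(a(z)-a(z)^*)$ and $\alpha_z(A)=W_z^*AW_z$. The \emph{Berezin transform} $\tilde A(z)\in\operatorname{End}U$ is the compression of $\alpha_z(A)$ to degree $0$. It determines $A$, and it turns $\partial_i$ and $\dbar_i$ into $\partial/\partial\bar z_i$ and $\partial/\partial z_i$. For a Schwartz function $\psi$, put $\psi*A=\int\psi(z)\alpha_{-z}(A)\,dz$. The heat operator $P_t=e^{t\Delta}$ is the convolution with $(\pi t)^{-d}e^{-|z|^2/t}$.

A bounded function $\varphi:E\to\operatorname{End}U$ has the anti-Wick operator
\[
\Op(\varphi)=\pi^{-d}\int W_z\,\varphi(z)\Pi_0\,W_z^*\,dz .
\]
The map $\Op$ is unital and completely positive, and commutes with translations. Comparing Berezin transforms gives
\begin{equation*}
P_1A=\Op(\tilde A). \tag{2.1.1}
\end{equation*}

\pp{(2.2)} Let $N_s$ be the degree in the variables of $V_s$. Put
\[
M^2=\sum_{s\in\Ss_E}(1+N_s)^{-1},\qquad m(z)^2=\sum_{s\in\Ss_E}(1+|\pi_sz|^2)^{-1}.
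\]
The positive operator $M$ is invariant, and $M^{-2}\le1+N$. Along a generic ray, $m(z)$ is comparable to $1/|z|$. So a harmonic function which is $O(m)$ is zero.

Let $\Bb_E$ be the Banach space of operators with $\|A\|_\Bb=\|AM^{-1}\|+\|A^*M^{-1}\|<\infty$. Let $\Bb^0_E$ be the closure of the finite operators in $\Bb_E$. It consists of the $A$ for which $AM^{-1}$ and $A^*M^{-1}$ are compact. Let $\Kk_E$ be the space of compact operators on $\Ff_E$. For $F\subset E$, $\Bb_F$ is contained in $\Bb_E$.

The following estimates hold for $X$ bounded, $g\in G_E$ and $\eta\in S(E)\otimes U$:
\begin{gather*}
\|AXB\|_\Bb\le C\|A\|_\Bb\|X\|\,\|B\|_\Bb,\qquad \|Ag\|_\Bb=\|A\|_\Bb, \tag{2.2.1}\\
\|\alpha_z(A)\|_\Bb\le C(1+|z|)\|A\|_\Bb,\qquad m(z'+z)\le C(1+|z|)\,m(z'), \tag{2.2.2}\\
\|AW_z\eta\|\le C_\eta\|A\|_\Bb\,m(z),\qquad \|\Op(\varphi)\|_\Bb\le C\sup|\varphi|/m. \tag{2.2.3}
\end{gather*}
The first line is clear. For the second, invert the inequality $1+N_s\le C(1+|z|)^2\alpha_z(1+N_s)$. For the third, note that $N_s$ has a Poisson law of mean $|\pi_sz|^2$ in the coherent state at $z$, and that $\eta$ is a superposition of coherent states with a weight of Gaussian decay. Finally $\Op(\varphi)^*\Op(\varphi)\le\Op(|\varphi|^2)$, and $\Op(m^2)\le M^2$ because
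\[
\frac1{(k+1)!}\int_0^\infty\frac{t^{k+1}e^{-t}}{1+t}\,dt\le\frac1{k+1}.
\]

If $A$ is finite on $\Ff_F$, $0\neq F\subset E$, then $\|AW_z\eta\|$ has Gaussian decay in $|\pi_Fz|$. By density,
\begin{equation*}
\|AW_z\eta\|=o\big(m_E(z)\big)\ \text{ as }m_E(z)\to0,\qquad A\in\Bb^0_F. \tag{2.2.4}
\end{equation*}
Since $\alpha_z$ commutes with $\nabla$, each matrix coefficient of $\alpha_z(\nabla A)$ is a fixed linear combination of matrix coefficients of $\alpha_z(A)$. So these estimates also control derivatives of Berezin transforms. Convolution with a Schwartz function preserves $\Kk$, $\Bb$ and $\Bb^0$.

\pp{(2.3) LEMMA}\par
{\it The following estimates hold in the operator norm, and in the norm of $\Bb$.

(1) For $0<t\le1$, $\|\nabla P_tA\|\le Ct^{-1/2}\|A\|$ and $\|\nabla A-\nabla P_tA\|\le Ct^{1/2}\|\Delta A\|$. So $\nabla A$ is compact if $A$ is compact and $\Delta A$ is bounded, and $\nabla A\in\Bb^0$ if $A\in\Bb^0$ and $\Delta A\in\Bb$.

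(2) For every $\epsilon>0$ there is a Schwartz function $\psi$ such that, for all $A$,
\[
\|A-\Op(\psi*\tilde A)\|\le\epsilon\max\|\nabla A\| .
\]}

\pf For (1), differentiate the heat kernel, and use $A=P_tA-\int_0^tP_r\Delta A\,dr$. For (2), take a Schwartz function $\psi_0$ of integral $1$ whose Fourier transform has compact support. After a dilation of $\psi_0$, we have $\|A-\psi_0*A\|\le\epsilon\max\|\nabla A\|$. Now $\psi_0$ is the convolution of the kernel of $P_1$ with a Schwartz function $\psi$, and (2.1.1) applies. \fin

\pp{(2.4)} Let $\Xx_E$ be the space of invariant $w\in\Bb^0$ with $\Delta w\in\Bb^0$, with the norm $\|w\|_\Bb+\|\Delta w\|_\Bb$. The operator $\Delta$ is injective on $\Bb$, by (2.2). We give $\Yy_E=\Delta\Xx_E$ the norm of $\Xx_E$.

Finite operators are dense in $\Xx$, hence in $\Yy$. Indeed, let $\chi$ be a smooth cutoff function equal to $1$ near $0$. Then $\Delta(\chi(N/k)w)-\chi(N/k)\Delta w$ lives in degrees comparable to $k$. Its norm is $o(k^{-1/2})$, since $\nabla w$ is compact. So it tends to $0$ in $\Bb$.

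\pp{(2.4.1) LEMMA}\par
{\it Let $\Gamma$ be the Green function of $\Delta$ on $E$, and $q$ a continuous vector field with coefficients in $\operatorname{End}U$.

(1) $\sup|\nabla\Gamma*q|/m\le C\sup|q|/m^2$.

(2) Let $f\in\Bb^0$ be invariant. Assume that $\tilde f=\Delta\tilde v+\operatorname{div}q$, with $v\in\Bb^0$ and $q=o(m^2)$ at infinity. Then $f\in\Yy$, and $\|f\|_\Yy\le C(\|f\|_\Bb+\|v\|_\Bb+\sup|q|/m^2)$.}

\pf (1) We have $|\nabla\Gamma|\le C|z|^{1-2d}$. Integrating along $V_s^\perp$ reduces the claim to the inequality $|z|^{-3}*(1+|z|^2)^{-1}\le C(1+|z|)^{-1}$ on $\mathbb R^4$.

(2) Let $\varphi=\nabla\Gamma*q$, so that $\Delta\varphi=\operatorname{div}q$. If $q$ has compact support, then $\varphi=o(m)$ at infinity. By (1) and density, this holds for our $q$, and so $\Op(\varphi)\in\Bb^0$. By (2.1.1), the operator
\[
w=-\int_0^1P_tf\,dt+P_1v+\Op(\varphi)
\]
satisfies $\Delta w=f$, and it obeys the estimate. It is invariant because $\Delta$ is injective. \fin

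\pp{(2.5)} Let $\Ww_E\supset\Xx_E$ be the Banach space of the $w\in\Bb^0_E$ which commute with $N$ and satisfy $\nabla w\in\Bb_E$ and $\Delta w\in\Bb_E+\CC G_E$. By (2.3), $\nabla\Ww_E\subset\Kk_E$.

For example, let $E=V_s$, and let $e^{\pm i\phi}$ be the eigenvalues of $s$ on $E$, with partial degrees $n_1,n_2$. In positive degrees, one computes
\[
\Delta\Big(\frac{s}{1+N}\Big)=s\,\Big(2\cos\phi-2-\frac{2i\sin\phi\,(n_1-n_2)}{N(N+2)}\Big).
\]
Therefore
\begin{equation*}
p_s:=\frac{s}{(2\cos\phi-2)(1+N)}\in\Ww_{V_s},\qquad \Delta p_s-s\in\Bb^0_{V_s}. \tag{2.5.1}
\end{equation*}

\pp{(2.5.2) LEMMA}\par
{\it Let $E,F\in\Ee$ be nonzero, and $K\in\Kk_E$.

(1) $K\,\Kk_F\subset\Kk_{E+F}$.

(2) If $B\in\Bb^0_F$ or $B\in\nabla\Ww_F$, then $KBM_{E+F}^{-1}\in\Kk_{E+F}$.

(3) If $A\in\Bb^0_E$ and $w\in\Ww_F$, the Berezin transform of $A\,\nabla w$ is $o(m_{E+F}^2)$ at infinity in $E+F$.}

\pf On $S^k(E+F)\subset(E+F)^{\otimes k}$, the projection $\Pi_l$ of $\Ff_E$ is a sum of $O(k^l)$ tensor products of $\pi_E$ and $1-\pi_E$, each with at most $l$ factors $\pi_E$. The same holds for $F$, and $\|(1-\pi_E)(1-\pi_F)\|<1$ on $E+F$. So a product of finite operators on $\Ff_E$ and $\Ff_F$ decays exponentially with the degree. By density, we get (1) and the first case of (2).

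Now let $B=\nabla w$ with $w\in\Ww_F$. We may assume that $K$ is finite. Then $Kw$ and $(\nabla K)w$ lie in $\Bb^0_{E+F}$, and $\Delta(Kw)\in\Bb_{E+F}$ by (2.2.1). By (2.3), $K\nabla w=\nabla(Kw)-(\nabla K)w$ lies in $\Bb^0_{E+F}$.

In (3) we may assume that $A$ is finite, by (2.2.3). Write $A\nabla w=\nabla(Aw)-(\nabla A)w$. The Berezin transform of the right side is bounded by $C_A\|w\|_\Bb\,m_{E+F}^2$. So we may assume that $w$ is finite too, and then the claim is clear. \fin

\smallskip
It follows that a product $AKB$ lies in the space $\Bb^0$ of the sum of the subspaces involved, whenever $A$ and $B$ are as in (2), and $K$ is $1$ or is compact on some $\Ff_F$.

\sect{(3) SOLUTION OF THE TRACE EQUATION}

\pp{(3.1)} A family $(A^E)_{E\in\Ee}$ of operators on the spaces $\Ff_E$ has \emph{components} $A_E$, defined by $A^E=\sum_{F\subset E}A_F$. Each component is an integral combination of the $A^F$. The components of a product of two families are $\sum_{F+F'=E}A_FB_{F'}$. The family $(\gamma_E)$ has nonzero components only on planes.

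\pp{(3.1.1) PROPOSITION}\par
{\it Let $c$ be $U$-stable. For $\tau$ in an open interval containing $[0,1]$, there is a family of metrics $h^E(\tau)$ such that
\[
\mu\big(h^E(\tau)\big)=\zeta_E(\tau c),\qquad h^E(0)=1,\qquad h^{\{0\}}(\tau)=1 .
\]
Its components $w_E$, $E\neq0$, are real analytic functions of $\tau$ with values in $\Ww_E$.}

\smallskip
By (1.5) and induction on $E$, there is at most one family of solutions with $h^{\{0\}}=1$ and compact components. Hence $gh^Eg^{-1}=h^{gE}$ for $g\in G$, and $h^E$ commutes with the unitary automorphisms of the $G$-module $U$.

The proof occupies this section. We argue by induction. Changing notation, we assume that $V\in\Ee$ and $G=G_V$, and that $h^E$ is constructed for all $E\ne V$. Objects without index refer to $V$ and to the parameter $\tau c$.

For an invertible $h$, put $\Psi(h)=\mu(h)-\zeta$. We use two expressions:
\begin{align*}
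\Psi(h)&=\Delta h-\gamma-\sum_i\dbar_i\big((1-h^{-1})\,\partial_ih\big), \tag{3.1.2}\\
h\Psi(h)&=\Delta h-h\gamma-\sum_i(\dbar_ih)\,h^{-1}(\partial_ih). \tag{3.1.3}
\end{align*}

\pp{(3.2)} Put $w_{\{0\}}=1$, and
\[
h'=\sum_{F\neq V}w_F,\qquad \Sigma=\sum_{F\ne V,\ F+V_s=V}2\tau c_s\,w_F\,s .
\]
Both operators are invariant. Both are Hermitian: $\Sigma$ is the top component of the Hermitian family formed by the $h^E\gamma_E$, $E\neq V$, and $h'\gamma$.

We need an invariant Hermitian $v\in\Ww$, analytic in $\tau$, such that $\Delta v-\Sigma\in\Bb^0$. If $d=2$, then $\Sigma=\gamma$, and we take $v=2\tau\sum c_sp_s$. If $d>2$, then $\Sigma\in\Bb$, and we take
\[
v=(\Delta-1)^{-1}\Sigma=-\int_0^\infty e^{-t}P_t\Sigma\,dt .
\]
It remains to see that $v\in\Bb^0$. By density, it is enough to treat a term $As$ with $A$ finite on $\Ff_F$. By (2.5.1) and (2.5.2), both $Ap_s$ and $(\Delta-1)(Ap_s)-As$ lie in $\Bb^0$. So $(\Delta-1)^{-1}(As)\in\Bb^0$.

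We look for the solution in the form
\begin{equation*}
h=h^V=h'+v+w,\qquad w\in\Xx. \tag{3.2.1}
\end{equation*}
Let $w$ be Hermitian. By (2.5.2), the family $(\varphi(h^E))$ has compact components for every polynomial $\varphi$, hence for every continuous function $\varphi$. Take $\varphi$ vanishing exactly on a half-line $[\delta,\infty)$, $\delta>0$, which contains the spectra of the $h^E$, $E\ne V$. Then $\varphi(h)$ is compact, so $h\ge\delta/2$ in large degrees. Therefore $h$ is a metric for a suitable finite $w$.

In the same way, the family $((h^E)^{-1})$ has compact components when $h$ is a metric. This remains true for every $w\in\Xx$ such that $h$ is invertible, since $h^{-1}$ changes by a compact operator. With $u=h-1$ we have $1-h^{-1}=u-uh^{-1}u$. So, by (2.5.2), the components of $1-h^{-1}$ lie in the spaces $\Bb^0_E$.

\pp{(3.2.2) LEMMA}\par
{\it $(\tau,w)\mapsto\Psi(h)$ is an analytic map with values in $\Yy$, on the open set where $h$ is invertible.}

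\pf The families $\Psi(h^E)$ and $h^E\Psi(h^E)$ vanish for $E\neq V$. So $\Psi(h)$ and $h\Psi(h)$ are equal to their top components. With $w_V=v+w$, formula (3.1.3) gives
\[
h\Psi(h)=(\Delta w_V-\Sigma)-w_V\gamma-\sum_i\ \sum_{F+F'+F''=V}(\dbar_iw_F)\,(h^{-1})_{F'}\,(\partial_iw_{F''}).
\]
This lies in $\Bb^0$, by (2.5.2). So does $\Psi(h)$, since $h^{-1}\in1+\Bb$.

By (3.1.2) and (2.5.2)(3), the Berezin transform of $\Psi(h)$ is $\Delta\tilde w_V+\operatorname{div}q$, with $q=o(m^2)$. When $d=2$, this includes the term $\tilde\gamma$, which has Gaussian decay and is the divergence of a field $O(|z|^{-3})$. We conclude by (2.4.1). All the operations used are bounded multilinear maps and inversions, so the map is analytic. \fin

\pp{(3.3)} Let $L_E$ be the differential of $\mu$ at $h^E$, where $h^E$ is regarded as an operator on $\Ff_V$:
\begin{equation*}
L_Ew=\sum_i\dbar_i\big(h^{-1}\partial_iw-h^{-1}wh^{-1}\partial_ih\big),\qquad h=h^E. \tag{3.3.1}
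\end{equation*}
Let $\Nn_E$ be the space of bounded operators $w$ on $\Ff_V$ which commute with $G_E$, have bounded $\nabla w$, and satisfy $\tilde w=O(m_E)$ and $L_Ew=0$. They need not commute with $N$. By convention $m_{\{0\}}=0$, so $\Nn_{\{0\}}=0$.

These spaces appear as limits. Let $z_n$ be a sequence in $V$. After extraction, each $|\pi_sz_n|$, $s\in\Ss_E$, is bounded or tends to infinity. Let $F\subset E$ be the span of the $V_s$ of the first kind. We may assume that $\pi_Fz_n$ converges, and we put $y_n=z_n-\pi_Fz_n$.

The map $\alpha_{y_n}$ fixes the operators on $\Ff_F$. If $F'\subset E$, $F'\not\subset F$ and $K\in\Kk_{F'}$, then $\alpha_{y_n}(K)$ and its adjoint tend strongly to $0$. So the translates of $h^E$, $(h^E)^{-1}$ and $\nabla h^E$ tend in this sense to $h^F$, $(h^F)^{-1}$ and $\nabla h^F$. Passing to the limit in (3.3.1), we obtain:

\pp{(3.3.2)} {\it Let $w_n$ commute with $G_E$. Assume that $w_n$, $\nabla w_n$ and $\tilde w_n/m_E$ are uniformly bounded, and that $\|L_Ew_n\|\to0$. Then every weak limit of $\alpha_{y_n}(w_n)$ lies in $\Nn_F$. If $\Nn_F=0$, then $\tilde w_n(z_n)\to0$.}

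\pp{(3.3.3) LEMMA}\par
{\it $\Nn_E=0$ for $E\ne V$. If (3.2.1) is a metric with $\Psi(h)=0$, then also $\Nn_V=0$.}

\pf We use induction on $E$. Let $w\in\Nn_E$. By (3.3.2), $\tilde w(z)\to0$ uniformly as $|\pi_Ez|\to\infty$. By (2.3)(2), $w$ is a norm limit of anti-Wick operators whose symbols have the same property. Hence $\|w(1-\Pi_k)\|\to0$, where $\Pi_k$ refers to the degree in the variables of $E$.

Put $h=h^E$ and $u=h^{-1}w$. The equation $L_Ew=0$ reads $\Ll u=0$, where $\Ll u=\sum_i[[a_i^\dagger,u],a_i]$. Since $u$ commutes with $\sum_i[a_i^\dagger,a_i]=d+\gamma_E$, the Jacobi identity gives $\Ll(u^\dagger)=(\Ll u)^\dagger$. So we may assume that $u=u^\dagger$. With $J_i=[a_i^\dagger,u]$, we find
\[
\Ll(u^2)=\sum_i\big(J_iJ_i^\dagger+J_i^\dagger J_i\big)\ge0 .
\]
Here and below, the inner product is that of $h$. For $y\in E^\perp$, let $Y_k(y)$ be the compression of $\alpha_y(u^2)$ to $S^k(E)\otimes U$. Summing over a basis of $E$, we get
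\[
\Delta_yY_k+\sum_i\big(a_i^\dagger Y_{k+1}a_i+a_iY_{k-1}a_i^\dagger-Y_k\,a_i^\dagger a_i-a_ia_i^\dagger\,Y_k\big)\ge0 .
\]
Each $Y_k$ has bounded derivatives of all orders, and $\sup_y\|Y_k(y)\|\to0$.

Suppose that $\lambda=\sup_{k,y}\|Y_k(y)\|$ is positive. Replacing $(Y_k)$ by a limit of translates in $y$, we may assume that $Y_k(0)\xi=\lambda\xi$ for some $k$ and some $\xi\ne0$. Evaluate the inequality on $\xi$ at $y=0$. Its left side is a sum of nonpositive terms, among them $\langle a_i\xi,h(Y_{k+1}(0)-\lambda)a_i\xi\rangle$. So $\lambda$ is an eigenvalue of $Y_{k+1}(0)$, and then of all the following blocks. This is a contradiction. Thus $\lambda=0$, and $u=0$. \fin

\pp{(3.4) LEMMA}\par
{\it If (3.2.1) is a metric, then $L=L_V:\Xx\to\Yy$ is Fredholm of index $0$.}

\pf Let $w_n$ be a bounded sequence in $\Xx$ such that $Lw_n\to0$ in $\Yy$, and $\Pi_kw_n\to0$ for every $k$. We show that $w_n\to0$ in $\Xx$.

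By (3.3.2) and (3.3.3), $\tilde w_n(z_n)\to0$ whenever $z_n\to\infty$. For bounded $z_n$ this follows from $\Pi_kw_n\to0$. So $\sup|\tilde w_n|\to0$. By (2.3), $w_n$ and $\nabla w_n$ tend to $0$ in the operator norm.

Put $u=h-1$ and $w'=h^{-1}wh^{-1}$. Then $Lw=\Delta w-\sum_i\dbar_iR_i(w)$, where
\[
R_i(w)=(1-h^{-1})\partial_iw+w'\partial_iu=(1-h^{-1})\partial_iw+\partial_i(w'u)-(\partial_iw')\,u .
\]
The first expression shows that $\|R_i(w_n)\|\to0$. The second one, with (2.2.3) and (2.2.4), shows that the Berezin transform of $R_i(w_n)$ is $o(m^2)$ as $m\to0$, uniformly in $n$. Hence this transform, divided by $m^2$, tends uniformly to $0$.

Let $w_n''=\Delta^{-1}Lw_n$, which tends to $0$ in $\Xx$. Then $\Delta(w_n-w_n'')=\sum_i\dbar_iR_i(w_n)$. Since harmonic functions $O(m)$ vanish, (2.4.1)(1) gives $\sup|\tilde w_n|/m\to0$. By (2.3)(2) and (2.2), $w_n\to0$ in $\Bb$. Finally, differentiating (3.1.3) gives
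\[
\|\Delta w\|_\Bb\le C\big(\|Lw\|_\Bb+\|w\|_\Bb+\max\|\nabla w\|_\Bb\big),
\]
and the last term is absorbed by (2.3)(1). So $w_n\to0$ in $\Xx$.

It follows that $\|w\|_\Xx\le C(\|Lw\|_\Yy+\|\Pi_kw\|)$ for some $k$. So $L$ has closed range and finite-dimensional kernel, and its index is locally constant. The pairs $(\tau,w)$, with $w$ Hermitian, for which $h$ is a metric form an open set with nonempty convex fibres over an interval. This set is connected. It contains $(0,0)$, where $L=\Delta$. \fin

\pp{(3.5) LEMMA}\par
{\it For each $\tau\in[0,1]$, there is a metric (3.2.1) such that $\Psi(h)$ is finite.}

\pf Start from any metric $h_0$ of the form (3.2.1). Let $\Yy_k\subset\Yy$ consist of the operators which vanish in degrees $>k$. Their union is dense, so by (3.4) we have $L\Xx+\Yy_l=\Yy$ for some $l$. Thus $\Psi$, followed by the projection on $\Yy/\Yy_l$, is a submersion at $h_0$.

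For $k\ge l$, let $\delta(h)$ be the distance from $\Psi(h)$ to $\Yy_k$. By the implicit function theorem, there are $r,C>0$, independent of $k$, with the following property. If $\|h-h_0\|_\Xx\le r$ and $\delta(h)\le r$, there is $h_1$ with $\Psi(h_1)\in\Yy_k$ and $\|h_1-h\|_\Xx\le C\delta(h)$.

The operator $h_1$ need not be Hermitian. But (1.4.1) shows that $\Psi(h_1^*)\in\Yy_k$ as well. If $h$ is Hermitian, put $h_2=(h_1+h_1^*)/2$. Taylor's formula at $h_2$ gives
\[
\|h_2-h\|_\Xx\le C\delta(h),\qquad \delta(h_2)\le C'\delta(h)^2 .
\]
Take $k$ so large that $\delta(h_0)$ is small enough, and iterate $h\mapsto h_2$ from $h_0$. The iterates converge to the required metric. \fin

\pp{(3.6)} Fix such a metric $h$, with $\Psi(h)=0$ in degrees $>k_0$. We construct two barriers. Let $\dot h=\tau\,\partial_\tau(h'+v)$. This operator is invariant and Hermitian, and $\dot h$, $\nabla\dot h$, $\Delta\dot h$ are bounded. By (3.2.2), $L\dot h-\gamma$ lies in $\Yy$, so it is compact.

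Let $\beta=d-\frac18$, and let $k_1$ be large. In degrees $k\ge k_1$, put
\[
\epsilon_k=k_1^{-1/2}(k_1/k)^\beta,\qquad f_\pm(k)=\prod_{l\ge k}(1\mp\epsilon_l)^{-1},\qquad h^\pm=f_\pm(N)\,(h\pm\epsilon_N\dot h).
\]
Below, $o(1)$ refers to $k_1\to\infty$ and is uniform in $k>k_1$. In degree $k$ we have $\nabla\epsilon_N=O(\epsilon_kk^{-1/2})$ and $\Delta\epsilon_N=O(\epsilon_k/k)$. So the operator $h\pm\epsilon_N\dot h$ has
\[
\mu=d+\gamma\pm\epsilon_k(\gamma+o(1)),\qquad \sum_ia_ia_i^\dagger=k+O(k^{1/2}).
\]
The factor $f_\pm(N)$ multiplies $\sum a_i^\dagger a_i$ by $1\mp\epsilon_k$, and $\sum a_ia_i^\dagger$ by $1\mp\epsilon_{k-1}$. The terms $\epsilon_k\gamma$ cancel, and we are left with
\[
\mu(h^\pm)=\zeta\mp\epsilon_k\big(d-\beta+o(1)\big).
\]
Moreover $\pm\log f_\pm(k)$ is comparable to $k\epsilon_k$. So, for large $k_1$:

\pp{(3.6.1)} {\it $\mu(h^-)\ge\zeta\ge\mu(h^+)$ in degrees $>k_1$, and $h^-\le h\le h^+$ in degrees $\ge k_1$. In degree $k$, $h^\pm-h=O(k^{9/8-d})$. Finally, $\pm\log f_\pm(k_1)\to\infty$ as $k_1\to\infty$.}

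\pp{(3.7)} We now use stability. In this paragraph the inner product is that of $h$. Let $u$ be a self-adjoint invariant operator, with a homogeneous orthonormal basis of eigenvectors $\xi_p$ and eigenvalues $u_p$. Put $\psi(t)=e^t-1-t$, and
\[
A_{pq}=\sum_i|\langle\xi_p,ha_i\xi_q\rangle|^2,\qquad \Dd(u)=\sum_{p,q}A_{pq}\,\psi(u_p-u_q)-\tr\big(\Psi(h)u\big).
\]
This is a Kempf--Ness functional, with values in $(-\infty,+\infty]$. It vanishes at $0$, it is convex along rays, and it is lower semicontinuous for convergence in each degree. For finite $u$,
\[
\Dd(u)=\sum_i\tr\big(e^ua_ie^{-u}a_i^\dagger-a_ia_i^\dagger\big)+\tr(\zeta u).
\]
Hence, if $u$ is a critical point of $\Dd$ among the operators which vanish in degrees $\ge n$, then $\mu(he^u)=\zeta$ in degrees $<n$.

\pp{(3.7.1) LEMMA}\par
{\it If $u$ is compact and $\Dd(tu)\le0$ for all $t>0$, then $u=0$.}

\pf We must have $A_{pq}=0$ whenever $u_p>u_q$. So the eigenvectors with eigenvalue $\le\theta$ span a graded submodule of $S(V)\otimes U$. For $\theta<0$ it is finite-dimensional, hence zero. For $\theta>0$ the quotient $Q_\theta$ is finite-dimensional. By (1.4.3),
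\[
0\ge\lim_{t\to\infty}\frac{\Dd(tu)}t=\sum_{p,q}A_{pq}(u_q-u_p)-\tr\big(\Psi(h)u\big)=\int_0^\infty\tr(\zeta,Q_\theta)\,d\theta .
\]
Stability is a convex condition and holds at $0$, so $\tau c$ is $U$-stable. Thus all $Q_\theta$ vanish, and $u=0$. \fin

\smallskip
In particular, among the operators which vanish in degrees $\ge n$, the closed star-shaped set $\{\Dd\le0\}$ contains no ray. So it is compact, and $\Dd$ has a minimum $u_n$ there.

\pp{(3.7.2) LEMMA}\par
{\it The norms $\|u_n\|$ are bounded.}

\pf By (1.5), applied to $h$ and $he^{u_n}$ in both orders, $\|u_n\|$ is reached in a degree $\le k_0$. Suppose that $\|u_n\|\to\infty$ along a subsequence. We may assume that $u_n'=u_n/\|u_n\|$ converges in each degree to some $u\neq0$. Then $\Dd(tu)\le0$ for all $t>0$. We show that $u$ is compact, which contradicts (3.7.1).

We have $\Dd(u_n')\le0$, and $\psi(t)\ge t^2/4$ on $[-2,2]$. So the $\dbar_iu_n'$ are bounded in Hilbert--Schmidt norm, for $h$ and hence for the Fock inner product. For the latter, a finite operator $A$ satisfies $\sum\|\partial_iA\|^2_{HS}=\sum\|\dbar_iA\|^2_{HS}$. So all the $\nabla u_n'$ are bounded in that norm.

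It follows that $u_n'-P_1u_n'$ is bounded in Hilbert--Schmidt norm, and that the gradient of $\tilde u_n'$ is bounded in $L^2(V)$. By the Sobolev inequality, $\tilde u_n'$ is bounded in $L^{2d/(d-1)}$. In the limit, $u=(u-P_1u)+\Op(\tilde u)$. The first term is Hilbert--Schmidt. The second has a bounded symbol in $L^{2d/(d-1)}$, so it is compact too. \fin

\pp{(3.8)} \underline{End of the proof of (3.1.1)}: By (3.7.2) and (3.6.1), we can choose $k_1$ so that, for all $n>k_1$, the inequalities $h^-\le he^{u_n}\le h^+$ hold in degrees $k_1$ and $n$. By (1.5), they hold in all the degrees between. A subsequence of $he^{u_n}$ converges in each degree to a metric $h_\infty$ with
\[
\mu(h_\infty)=\zeta,\qquad h_\infty-h=O(k^{9/8-d})\ \text{ in degree }k .
\]

We claim that $h_\infty-h\in\Xx$. It suffices that this operator and its Laplacian be $o(k^{-1/2})$ in degree $k$. For $d\ge4$ this is clear, since $\Delta$ multiplies norms by $O(k)$. For $d=2$ we have $\nabla h=O(k^{-1/2})$ and $\nabla h_\infty=O(k^{-3/8})$. Subtracting the two equations (3.1.3) gives $\Delta(h_\infty-h)=O(k^{-3/4})$, which proves the claim.

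So for each $\tau\in[0,1]$ there is a solution of the form (3.2.1), unique by (1.5). At this solution $L$ is invertible, by (3.3.3) and (3.4). The implicit function theorem gives solutions for nearby $\tau$, which depend analytically on $\tau$. They are Hermitian, by (1.4.1) and local uniqueness. By (1.5), these local families agree with one another. \fin

\sect{(4) THE SRA-RELATIONS AND THE SUPERTRACE}

\pp{(4.1)} We return to an arbitrary pair $(V,G)$, and to a $U$-stable $c$. Let $h(\tau)$ be the metric of (3.1.1) for the largest element of $\Ee$, regarded as an operator on $\Ff_V$. It commutes with $G$, and $\mu(h)=\dim V+2\tau\sum c_ss$. If $\Ss$ is empty, then $h=1$ and the results below are immediate.

Put $D_x=a(jx)^\dagger$. These operators commute with one another, and they are linear and $G$-equivariant in $x$. Let $\delta_x=\ad a(x)$ and $\delta'_x=\ad a(jx)^*$. These derivations commute. For an orthonormal basis $(x_i)$ of $V$, the tensor $\sum x_i\otimes jx_i$ is skew-symmetric, and $\Delta=\sum_i\delta'_{jx_i}\delta_{x_i}$.

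\pp{(4.2) PROPOSITION}\par
{\it The operators $\rho(x)=a(x)+\frac12D_x$ and the action of $G$ define a representation of $H_{\tau c}$ on $S(V)\otimes U$, for every $\tau\in[0,1]$.}

\pf Let $\kappa$ correspond to $\tau c$. We must show that
\[
\Omega(x,y)=[D_x,a(y)]-[D_y,a(x)]-2\kappa(x,y)
\]
vanishes. The trace equation says that $\sum_i\Omega(x_i,jx_i)=0$.

For $t\in\CC$, put $\rho_t(x)=a(x)+tD_x$, so that $[\rho_t(x),\rho_t(y)]=t(\Omega+2\kappa)(x,y)$. We have $[\rho_t(z),s]=\rho_t(z-sz)s$. The cyclic sum of $\omega_s(x,y)(z-sz)$ is zero, since it is an alternating trilinear map which factors through the plane $V_s$. So the Jacobi identity gives
\[
\sum_{\rm cyclic}[\rho_t(z),\Omega(x,y)]=0\qquad\text{for all }t .
\]
In each degree, $\Omega$ is analytic in $\tau$, and it vanishes at $\tau=0$. If it is not identically zero, let $\Omega_l$ be its first nonzero Taylor coefficient at $0$. Then
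\[
\sum_{\rm cyclic}\delta_z\Omega_l(x,y)=0,\qquad \sum_{\rm cyclic}\delta'_z\Omega_l(x,y)=0,\qquad \sum_i\Omega_l(x_i,jx_i)=0 .
\]
Contract the second identity with $\sum x_i\otimes jx_i$. By the third one, we get $\sum_i\delta'_{jx_i}\Omega_l(x_i,y)=0$. Now put $z=x_i$ in the first identity, apply $\delta'_{jx_i}$, and sum over $i$. The result is $\Delta\Omega_l=0$.

On the other hand, $D_x-a(jx)^*=h^{-1}\delta'_xh$ is analytic with values in $\Bb$. So $\Omega_l(x,y)$ is a combination of derivatives of elements of $\Bb$ and of reflections $s$. Its Berezin transform is harmonic and $O(m)$, hence zero. This is a contradiction. \fin

\pp{(4.3)} Now let $U=\CC G\ee$, so that $S(V)\otimes U=\Lambda\ee$. With the inner product $(\,\cdot\,,\cdot\,)$ of (1.4), define
\[
T(b)=\big(\ee,\rho(b)\ee\big),\qquad b\in\ee H_{\tau c}\ee .
\]
This linear form vanishes on odd elements.

\pp{(4.3.1) PROPOSITION}\par
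{\it $T$ is a supertrace, for every $\tau\in[0,1]$.}

\pf Assume first that $\ee=1$. Right multiplication by $G$ is unitary and commutes with $\rho$, by (3.1). This gives $T(gb)=T(bg)$.

Let $r(y)$ be right multiplication by $y\in V$ on $\Lambda$, that is, $r(y)(f\otimes g)=f\,g(y)\otimes g$. It commutes with $G$ and with the $a(x)$. So $D'_y=r(jy)^\dagger$ commutes with $G$ and with the $D_x$. Fix $y$. We claim that
\[
\Theta(x)=[D_x,r(y)]-[a(x),D'_y]
\]
vanishes. At $\tau=0$, it acts on $S(V)\otimes g$ by $\omega(x,gy)+\omega(gy,x)=0$.

We have $[\rho_t(x),r(y)-tD'_y]=t\,\Theta(x)$. By (4.2), $[\rho_t(x),\rho_t(z)]$ lies in $\CC G$, so it commutes with $r(y)-tD_y'$. Hence $[\rho_t(x),\Theta(z)]$ is symmetric in $x$ and $z$. If $\Theta_l$ is the first nonzero Taylor coefficient, then $\delta_x\Theta_l(z)$ and $\delta'_x\Theta_l(z)$ are symmetric. Therefore $\sum_i\delta'_{jx_i}\Theta_l(x_i)=0$, and
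\[
\Delta\Theta_l(x)=\delta_x\sum_i\delta'_{jx_i}\Theta_l(x_i)=0 .
\]
So the Berezin transform of $\Theta_l(x)$ is a harmonic function of polynomial growth, hence a polynomial. To prove the claim, we show that it tends to $0$ along generic rays.

The Taylor coefficients $u$ of $h^{\pm1}-1$ commute with $N$ and lie in $\sum_F\Bb^0_F$. By (2.2.4), $\|uW_z\eta\|$ and $\|u^*W_z\eta\|$ are $o(1/|z|)$ along a generic ray. Consider matrix coefficients between vectors $W_z\eta$ and $W_z\eta'$. For the Taylor coefficients of
\[
B_x=D_x-a(jx)^*=\delta'_xh+(h^{-1}-1)\,\delta'_xh,
\]
they are $o(1/|z|)$. For the Taylor coefficients of
\[
B'_y=D'_y-r(jy)^*=h^{-1}r(jy)^*h-r(jy)^*,
\]
they are $o(1)$, because $\|(1+N)^{1/2}W_z\eta\|=O(|z|)$. Now $\Theta(x)=[B_x,r(y)]-\delta_xB_y'$. Moreover $\alpha_z(r(y))-r(y)$ is an endomorphism of $U$ of norm $O(|z|)$. So the Berezin transform of $\Theta_l(x)$ is $o(1)$, and the claim follows.

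Thus $R_y=r(y)-r(jy)^\ddagger$ commutes with $\rho(H_{\tau c})$. Since $R_y1=\rho(y)1$, we get
\[
T(by)=\big(1,R_y\rho(b)1\big)=-\big(jy,\rho(b)1\big)=-T(yb).
\]
So $T$ is a supertrace.

Now let $\ee$ be arbitrary. For small $\tau$, the parameter $\tau c$ is $\CC G$-stable. By the uniqueness in (3.1), the metric for $\CC G\ee$ is then the restriction of the metric for $\CC G$. So $T$ is the restriction of a supertrace. For fixed homogeneous $b,b'\in\ee(T(V)\rtimes G)\ee$, the number $T(bb')-(-1)^{\deg b\,\deg b'}T(b'b)$ is analytic in $\tau$. It vanishes for small $\tau$, hence on $[0,1]$. \fin

\sect{(5) PROOFS OF THE THEOREMS}

\pp{(5.1)} \underline{Proof of Theorem 2}: By (4.2), applied to $(E,G_E)$ and to $(V,G)$, condition (1) implies (2) and the last assertion. By (1.4.3), (2) implies (1).

Suppose that (3) fails. Then there is a nonzero finite-dimensional $H_{\tau c}(E)$-module generated by an image of $U$. Its associated graded module is a quotient $Q$ of $S(E)\otimes U$. Since $\zeta_E(\tau c)$ is a sum of commutators, its trace on $Q$ is zero. So $\tau c$ is not $U$-stable, and by convexity neither is $c$.

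Conversely, suppose that $c$ is not $U$-stable. The $\tau\ge0$ such that $\tau c$ is stable form an interval which contains all small $\tau$. By (3.1.1) and (1.4.3), it has the form $[0,\tau_0)$, with $\tau_0\le1$. So there are $E$ and $Q\ne0$ with $\tr(\zeta_E(\tau_0c),Q)=0$.

For $\tau<\tau_0$, consider the metric $h^E(\tau)$ and the projection $P$ attached to $Q$. By (1.4.3), $(1-P)\rho(x)P$ and $P\rho(x)(1-P)$ tend to $0$ as $\tau\to\tau_0$. By (1.4.3) for the projections $\Pi_k$, the operators $P\rho(x)P$ remain bounded. Identify the range of $P$ with a fixed unitary $G_E$-module isomorphic to $Q$. Along a subsequence, the operators $P\rho(x)P$ converge to a representation of $H_{\tau_0c}(E)$. It contains the part of degree $0$ of $Q$, which is a nonzero quotient of $U$. So (3) fails. \fin

\pp{(5.2)} \underline{Proof of Theorem 3}: Take $\tau=1$ in section 4. The map $b\mapsto\rho(b)\ee$ from $\ee H_c\ee$ to $\ee\Lambda\ee$ preserves filtration and parity, and its associated graded map is the identity. Let $q$ be its inverse.

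An element of filtration degree $k$ lowers the degree by at most $k$. So, for $b'$ homogeneous,
\begin{equation*}
T\big(X\,q(b')\big)=\big(\ee,\rho(X)b'\big)=0\quad\text{if $X$ has filtration degree}<\deg b'. \tag{5.2.1}
\end{equation*}
Since $T$ is a supertrace, $T(q(b^\circ)q(b'))=0$ whenever $b$ and $b'$ are homogeneous of different degrees.

The part of $\rho(x^\circ)$ which lowers the degree is $a(x)^\ddagger$. So, for $b$ of degree $k$, the part of degree $-k$ of $\rho(q(b^\circ))$ is the adjoint of multiplication by $b$. Hence, for all $b$ and $b'$,
\[
T\big(q(b^\circ)q(b')\big)=(b,b'),
\]
and the star-product is unitary.

Finally, let $b,b',b''$ have degrees $k,l,i$. Then $(b'',b*b')=T(q(b''^\circ)q(b)q(b'))$. By (5.2.1), this vanishes if $l>i+k$. After a cyclic permutation, we see that it also vanishes if $k>i+l$. So the star-product is short. The second assertion of Theorem 3 is the case of the trivial module $U$, combined with Theorem 2. \fin

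\pp{(5.3)} \underline{Proof of Theorem 1}: Every simple $G_E$-module is a quotient of $S(E)\otimes\CC G$. So (3) means that $c$ is $\CC G$-stable, and it implies (1) by Theorem 3. With (1.3), this shows that (1), (2) and (3) are equivalent.

For (4), we use the following consequence of the description of primitive ideals by I. Losev [16, \S1.3]. The algebra $H_c$ is simple if and only if, for every nontrivial stabilizer $G'$ of a point of $V$, the Symplectic Reflection Algebra of $((V^{G'})^\perp,G')$, with the restricted parameter, has no nonzero finite-dimensional module.

Assume (2), which then holds for all $\tau c$, $0\le\tau\le1$. For $0\ne x\perp V^{G'}$, the commutator $[x,jx]$ in the algebra of $G'$ is the part of $\kappa(x,jx)$ which lies in $\CC G'$. It is positive definite, so it cannot have trace zero on a nonzero module. This gives (4).

Assume that $c$ is real and that (3) fails. By Theorem 2, some $H_{\tau c}(E)$ has a nonzero finite-dimensional module. Let $G'$ be the pointwise stabilizer of $E^\perp$. Then $V^{G'}=E^\perp$, and the symplectic reflections of $G'$ are those of $G_E$. So the algebra of $(E,G')$ is free of finite rank over $H_{\tau c}(E)$, and we can induce our module to it. Hence $H_{\tau c}$ is not simple. \fin

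\pp{(5.4) {\it Remark}:} The region of Theorem 3 can be much larger than that of Theorem 1. Let $G=S_n$ act on the double of its reflection representation. Condition (3) of Theorem 1 is $|c|<2/n$.

By [3], for $k\ge2$ the algebra of $S_k$ has a finite-dimensional simple module exactly when $c=\pm2r/k$, with $r>0$ prime to $k$. As an $S_k$-module, it is the permutation module on $(\mathbb Z/r)^{k-1}$ if $c<0$, and its twist by the sign if $c>0$. In the second case it has invariants only if $r>k$. So Theorem 3 applies to the spherical subalgebra exactly for $-2/n<c<2+2/n$. The midpoint $c=1$ of this interval is the canonical quantization.

\sect{References}

\noindent[ 1 ] Alev J., Farinati M.A., Lambre T., Solotar A.L.: Homologie des invariants d'une alg\`ebre de Weyl sous l'action d'un groupe fini, J. Algebra 232 (2000), 564--577.

\noindent[ 2 ] Beem C., Peelaers W., Rastelli L.: Deformation quantization and superconformal symmetry in three dimensions, Comm. Math. Phys. 354 (2017), 345--392.

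\noindent[ 3 ] Berest Yu., Etingof P., Ginzburg V.: Finite-dimensional representations of rational Cherednik algebras, Int. Math. Res. Not. 2003, no. 19, 1053--1088.

\noindent[ 4 ] Bhattacharya G., Kontsevich M.: A generalization of King's equation via noncommutative geometry, arXiv:2003.03171.

\noindent[ 5 ] Dedushenko M., Pufu S., Yacoby R.: A one-dimensional theory for Higgs branch operators, J. High Energy Phys. 03 (2018), 138.

\noindent[ 6 ] Etingof P., Ginzburg V.: Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism, Invent. Math. 147 (2002), 243--348.

\noindent[ 7 ] Etingof P., Klyuev D., Rains E., Stryker D.: Twisted traces and positive forms on quantized Kleinian singularities of type A, SIGMA 17 (2021), 029.

\noindent[ 8 ] Etingof P., Stryker D.: Short star-products for filtered quantizations, I, SIGMA 16 (2020), 014.

\noindent[ 9 ] Georgescu V., Iftimovici A.: Crossed products of $C^*$-algebras and spectral analysis of quantum Hamiltonians, Comm. Math. Phys. 228 (2002), 519--560.

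\noindent[ 10 ] Griffeth S.: The $n!$ theorem via quaternionic rotation of Cherednik algebras, arXiv:2611.27113.

\noindent[ 11 ] Griffeth S.: A non-abelian Hodge theorem for quaternionic reflection groups, arXiv:2612.47313.

\noindent[ 12 ] Joyce D.: Quasi-ALE metrics with holonomy $SU(m)$ and $Sp(m)$, Ann. Global Anal. Geom. 19 (2001), 103--132.

\noindent[ 13 ] King A.: Moduli of representations of finite-dimensional algebras, Quart. J. Math. Oxford 45 (1994), 515--530.

\noindent[ 14 ] Klyuev D.: Residue construction of quantized Coulomb branches, arXiv:2608.01379.

\noindent[ 15 ] Kolb S., Yakimov M.: Short star products for quantum symmetric pairs and applications, arXiv:2603.06132.

\noindent[ 16 ] Losev I.: Completions of symplectic reflection algebras, Selecta Math. 18 (2012), 179--251.

\noindent[ 17 ] Nekrasov N.: Noncommutative instantons revisited, hep-th/0010017.

\noindent[ 18 ] Pinczon G.: On two theorems about symplectic reflection algebras, Lett. Math. Phys. 82 (2007), 237--253.

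\noindent[ 19 ] Pinczon G., Ushirobira R.: Supertrace and superquadratic Lie structure on the Weyl algebra, and applications to formal inverse Weyl transform, Lett. Math. Phys. 74 (2005), 263--291.

\noindent[ 20 ] Uhlenbeck K., Yau S.T.: On the existence of Hermitian--Yang--Mills connections in stable vector bundles, Comm. Pure Appl. Math. 39 (1986), S257--S293.

\noindent[ 21 ] Werner R.: Quantum harmonic analysis on phase space, J. Math. Phys. 25 (1984), 1404--1411.

\end{document}
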